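\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\bH}{\mathbb H}
\newcommand{\bU}{\mathbb U}
\newcommand{\I}{\mathbf I}
\newcommand{\M}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
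\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fz}{\mathfrak z}
\newcommand{\el}{\mathrm{ell}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Coh}{\mathrm{Coh}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\add}{\mathrm{add}}
\newcommand{\sHom}{\mathcal Hom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title{Very stable Higgs bundles, vanishing cycles\\ and hyperholomorphic mirrors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the mirror symmetry conjecture of Hausel and Hitchin for very stable Higgs bundles of every rank and type. The Fourier--Mukai transform of the upward flow extends to a vector bundle on the whole moduli space of stable Higgs bundles, and this bundle is hyperholomorphic for Hitchin's metric. We deduce the predicted reciprocity law for its $\C^*$-characters. The construction also applies to unstable chains, where it comes with a product formula for the multiplicities of infinite families of components of the global nilpotent cone. The proof uses Hecke eigensheaves, twistor $D$-modules and the vanishing cycles of a homogeneous generating function for the upward flow.
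\end{abstract}

\tableofcontents

\section{Introduction}

Let $C$ be a smooth complex projective curve of genus $g\geq 2$ with canonical bundle $K$, and let $n\geq 2$. Write $\M$ for the moduli space of semistable Higgs bundles of rank $n$ and degree $-n(n-1)(g-1)$, write $\M^s$ for its stable locus, and let $h:\M\to\cA$ be the Hitchin map. The group $\T=\C^*$ rescales the Higgs field. A stable fixed point $\cE$ has an \emph{upward flow} $W^+_\cE$, the Lagrangian affine space of points which converge to $\cE$ as the scalar tends to $0$. The Hitchin section is the upward flow $W_0^+$ of the canonical uniformising Higgs bundle $\cE_0$.

Extending a notion of Drinfeld and Laumon \cite{La88}, Hausel and Hitchin \cite{HH} call $\cE$ \emph{very stable} if $W^+_\cE\cap h^{-1}(0)=\{\cE\}$. In this case $h:W^+_\cE\to\cA$ is finite and flat. Its degree is the multiplicity of the component of the nilpotent cone through $\cE$. The $\T$-character $m_\cE(t)$ of the fibre of $h_*\cO_{W^+_\cE}$ at $0$ is their \emph{equivariant multiplicity}.

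Their motivation was the prediction of Kapustin and Witten \cite{KW} that mirror symmetry exchanges complex Lagrangians and hyperholomorphic sheaves. Let $\cA^\el\subset\cA$ be the locus of integral spectral curves, so that $\M^\el=h^{-1}(\cA^\el)$ is a relative compactified Jacobian. Let $\cP$ be Arinkin's Poincar\'e sheaf \cite{Ar} on $\M^\el\times_\cA\M^\el$. The mirror of an upward flow should extend the Fourier--Mukai transform
\[
S(\cO_{W^+_\cE})=\pi_{2*}\big(\cP|_{W^+_\cE\times_\cA\M^\el}\big).
\]
Hausel and Hitchin conjecture in \cite[\S1]{HH} that the mirror is a hyperholomorphic vector bundle exactly when $\cE$ is very stable, and that its fibre at $\cE_0$ then has character $m_\cE(t)$. Here \emph{hyperholomorphic} means that the holomorphic structure comes from a unitary connection whose curvature has type $(1,1)$ in every complex structure of Hitchin's hyperk\"ahler metric.

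They construct the mirror when $\cE$ has type $(1,\dots,1)$, that is, when it is a chain of line bundles \cite[Theorem 1.5]{HH}. It is then a tensor product of exterior powers of universal bundles, and inherits its connection from them. For other types no such formula is available, and there are two problems: to extend the transform over the non-reduced fibres of $h$, and to find the connection. We solve both.

\begin{theorem}\label{main}
Let $\cE$ be a very stable Higgs bundle of any type.
\begin{enumerate}
\item The transform $S(\cO_{W^+_\cE})$ extends to a $\T$-equivariant vector bundle $\Lambda_\cE$ on $\M^s$.
\item The bundle $\Lambda_\cE$ carries an irreducible hyperholomorphic connection.
\item Its restriction to $W_0^+\cong\cA$ is equivariantly isomorphic to $h_*\cO_{W^+_\cE}$. In particular $\chi_\T(\Lambda_\cE|_{\cE_0})=m_\cE(t)$.
\end{enumerate}
Conversely, let $(g,n)\neq(2,2)$ and let $\cE$ be a stable fixed point such that $S(\cO_{W^+_\cE})$ is a non-zero vector bundle of finite rank. Then $\cE$ is very stable.
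\end{theorem}

The case $(g,n)=(2,2)$ is the only one in which $\cA\setminus\cA^\el$ contains a divisor. In all other cases $\Lambda_\cE$ is determined by part 1.

Put $m_{\cE,\cF}(t)=\chi_\T(\Lambda_\cE|_\cF)$. A reciprocity law for these characters is predicted at the end of \cite[\S6]{HH}. It holds already for the underlying vector spaces.

\begin{theorem}\label{recip}
Let $(g,n)\neq(2,2)$ and let $\cE,\cF$ be very stable. There is a $\T$-equivariant isomorphism of $\C[\cA]$-modules
$H^0(W^+_\cF;\Lambda_\cE)\cong H^0(W^+_\cE;\Lambda_\cF)$. Consequently
\[
m_\cF(t)\,m_{\cE,\cF}(t)=m_\cE(t)\,m_{\cF,\cE}(t).
\]
\end{theorem}

Our construction takes place on the stack of Higgs bundles and does not need $\cE$ to be stable. This gives many more examples. Let $n_0<\dots<n_k$ be positive integers with sum $n$, and put $n_{-1}=0$. Let $d_0,\dots,d_k$ be integers whose slopes $\mu_i=d_i/n_i$ satisfy
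\begin{equation}\label{gaps}
\mu_{i+1}-\mu_i>2g-2+n_{i-1}(\mu_i-\mu_{i-1}+2g-2),\qquad 0\leq i<k,
\end{equation}
the last term being absent for $i=0$. Consider the Harder--Narasimhan stratum with these ranks and degrees. The closure of its conormal bundle is a component of the nilpotent cone in the stack. Its Jordan type is the partition conjugate to $(n_k,\dots,n_0)$. Every Jordan type which has blocks of all sizes up to the largest arises in this way.

\begin{theorem}\label{unstable}
The multiplicity of this component is
\[
m=\prod_{i=2}^n i^{(2i-1)(g-1)}\ \prod_{j=1}^k (j+1)^{e_j},
\]
where
\[
e_j=\sum_{i=0}^{k-j}n_in_{i+j}(\mu_{i+j}-\mu_i-g+1)-\sum_{i=0}^{k-j-1}n_in_{i+j+1}(\mu_{i+j+1}-\mu_i+g-1).
\]
At its general point there is a conic transversal slice $W$, finite and flat of degree $m$ over $\cA$. If $n$ divides $\sum d_i$, the Fourier--Mukai transform of $\cO_W$ over a dense open subset of $\cA$ extends to a hyperholomorphic bundle of rank $m$ on $\M^s$.
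\end{theorem}

The idea of the proof is the following. We write $W^+_\cE$ as the reduction of the graph of $df$, where $f$ is a function of weight one on a chart of the stack of bundles. A point $\sigma\in\M^s$ gives an irreducible flat connection, and hence a Hecke eigensheaf. Up to a normalising line, the fibre of $\Lambda_\cE$ at $\sigma$ is the space of vanishing cycles of this eigensheaf along $f$. Very stability concentrates the vanishing cycles at one point. Homogeneity makes their monodromy trivial, so that their twistor structure is pure, and this gives the connection. The Fourier--Mukai transform, on the other hand, is a sum over points of the upward flow far from the nilpotent cone. Homogeneity is used a second time to identify this sum with the vanishing cycles (Proposition~\ref{compare}).

The proof rests on Saito's and Mochizuki's theories, on the construction of eigensheaves in \cite{FGV,Ga}, and on the computation of their characteristic cycle by Gaitsgory and Raskin \cite{GR1,GR5}. We state what we need in Subsection~\ref{twistor} and Theorem~\ref{langlands}.

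We mention the closest earlier work. For type $(1,\dots,1)$, Fang \cite{Fa} extended the computation of \cite{HH} to singular spectral curves, and Gonz\'alez \cite{Go} studied other groups. Fixed points of other types are studied in \cite{PN} and \cite[\S11]{CC}, and analogues for Hilbert schemes in \cite{MZ}. That non-abelian Hodge theory should turn eigensheaves into Poincar\'e bundles is the programme of Donagi and Pantev \cite{DP}, carried out for rank two in genus two in \cite{DPS}. Its relevance to cotangent fibres is pointed out in \cite[\S8.3]{HH}. Proposition~\ref{limit} is the part of this programme which we need. The Whittaker functional, which corresponds to $\cE_0$, was described microlocally by Nadler--Taylor \cite{NT} and F\ae rgeman--Raskin \cite{FR}. Proposition~\ref{compare} is in the spirit of the comparison of vanishing cycles with twisted de Rham cohomology in \cite{SS}, and Proposition~\ref{hyper} generalises Hitchin's construction of the Dirac--Higgs bundle \cite{Hi}.

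Section~\ref{hodge} produces hyperholomorphic bundles from mixed Hodge modules. Section~\ref{eigen} puts the eigensheaves in a family and finds its classical limit. Section~\ref{vanishing} studies their vanishing cycles. Theorems~\ref{main} and~\ref{recip} are proved in Section~\ref{mirror}, and Theorem~\ref{unstable} in Section~\ref{chains}. Section~\ref{further} lists what is left open.

\section{Hodge modules and hyperholomorphic bundles}\label{hodge}

\subsection{Twistor $D$-modules}\label{twistor}

Let $X$ be a smooth quasi-projective variety. Let $\mathcal R_X$ be the algebra on $X\times\C_\lambda$ generated by functions and by $\lambda$ times the vector fields on $X$. A mixed twistor $D$-module $\cT$ consists of two $\mathcal R_X$-modules $\cT',\cT''$, a sesquilinear pairing between them, and a weight filtration. We use only algebraic ones, which extend to a projective compactification of $X$. The restriction of $\cT''$ to $\lambda=1$ is the \emph{underlying $D$-module}. Its restriction to $\lambda=0$ is a coherent algebraic sheaf on $T^*X$, which we call the \emph{Higgs sheaf}. We need the following results of Sabbah \cite{Sab} and Mochizuki \cite{Mo11,Mo15}.

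\begin{itemize}
\item[(T1)] Mixed twistor $D$-modules form an abelian category. The modules $\cT'$ and $\cT''$ are flat over $\C_\lambda$, and passing to the underlying $D$-module is exact and faithful. When $X$ is a point, the pairing glues $\cT''$ to the conjugate dual of $\cT'$ and gives a bundle on $\mathbb P^1$. If $\cT$ is pure of weight $w$, this bundle is a sum of copies of $\cO(w)$.

\item[(T2)] The Rees construction $R_F$ takes mixed Hodge modules to mixed twistor $D$-modules. The latter are preserved by tensoring with a harmonic bundle, by smooth pull-back, by projective direct image and by the vanishing cycle functor $\phi_f$. These operations are given by the usual formulae on $\mathcal R$-modules and pairings, and $\phi_f$ commutes with the others. Tensoring with a harmonic bundle preserves weights and polarisations. The $i$th projective direct image of a polarised module of weight $w$ is pure of weight $w+i$, hard Lefschetz holds, and the primitive parts are polarised. If $\cT$ is pure, the weight filtration on the unipotent part of $\phi_f\cT$ is the monodromy filtration. See \cite[Chapter 18]{Mo11} and \cite[Chapters 7, 11, 13, 14]{Mo15}.

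\item[(T3)] A simple holonomic algebraic $D$-module underlies a pure twistor $D$-module of purely imaginary type, which is unique up to isomorphism and Tate twist \cite[Chapter 19]{Mo11}. Hodge modules have this type, and the operations in (T2) preserve it.

\item[(T4)] The Higgs sheaf is Cohen--Macaulay of pure dimension $\dim X$. As the fibres of $T^*X$ are scaled to zero, its cycle specialises to the characteristic cycle of the underlying $D$-module.
\end{itemize}

The first assertion of (T4) is the restriction to $\lambda=0$ of the theorem that the dual of $\cT''$ is again a single flat module \cite[Chapter 13]{Mo15}. The second says that the characteristic cycle does not depend on $\lambda$ \cite[\S1.2]{Sab}. By (T1), a mixed twistor $D$-module with simple underlying $D$-module is pure.

\subsection{Kernels}

Let $\lambda:\cS\to\C$ be the moduli space of stable $\lambda$-connections of rank $n$ and degree $0$ \cite{Si}. It is smooth and carries an action of $\T$. We identify $\lambda^{-1}(0)$ with $\M^s$ by tensoring with a fixed $K^{(n-1)/2}$. The harmonic metric of $\sigma\in\M^s$ defines a holomorphic \emph{twistor section} $s_\sigma:\C\to\cS$, and each point of $\cS$ lies on exactly one of these. Write $\nabla_\sigma=s_\sigma(1)$. This is an irreducible flat connection.

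Fix a point $c\in C$ and a positive multiple $\ell$ of $n$. A universal $\lambda$-connection $\mathbb E$ exists locally on $\cS$. Scalars act trivially on
\[
\bU=\mathbb E^{\boxtimes\ell}\otimes(\det\mathbb E_c)^{-\ell/n},
\]
so $\bU$ is a globally defined family of $\lambda$-connections on $C^\ell$. Along $s_\sigma$ it is the $\mathcal R$-module of a harmonic bundle.

\begin{definition}
A \emph{kernel} on $X$ is an object $\cK$ of $D^b\mathrm{MHM}(X\times C^\ell)$ which is equivariant for the symmetric group $S_\ell$. Its transform is the complex
\[
\I(\cK)=\big(R\,\mathrm{pr}_*\DR_{C^\ell}(R_F\cK\otimes\bU)\big)^{S_\ell}
\]
on $X\times\cS$, where $\mathrm{pr}$ is the projection along $C^\ell$.
\end{definition}

The transform is a $\T$-equivariant family of complexes of coherent $\mathcal R_X$-modules. Its derived restriction to $\lambda=0$ is a complex $\I_0(\cK)$ of coherent sheaves on $T^*X\times\M^s$. Its derived fibre at $\nabla_\sigma$ is a complex of regular holonomic $D$-modules, which we write as $\cK*\nabla_\sigma$. By (T2) its restriction to $s_\sigma$ underlies a complex $\cT_\sigma(\cK)$ of mixed twistor $D$-modules.

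\begin{lemma}\label{flat}
Suppose that $\cK*\nabla_\sigma$ is concentrated in degree $0$ for all $\sigma$. Then so is the derived fibre of $\I(\cK)$ at every point of $\cS$, and $\I_0(\cK)$ is a sheaf, flat over $\M^s$, whose fibre at $\sigma$ is the Higgs sheaf of $\cT_\sigma(\cK)$. If $\cK*\nabla_\sigma=0$ for all $\sigma$, then $\I_0(\cK)=0$.
\end{lemma}

\begin{proof}
By (T1), the cohomology modules of $\cT_\sigma(\cK)$ are flat over $\C_\lambda$, and they vanish if they vanish at $\lambda=1$. This gives the statement on derived fibres. The rest is the fibrewise criterion for flatness of a complex of coherent sheaves.
\end{proof}

\subsection{The connection}

\begin{proposition}\label{hyper}
Let $\cK$ be a kernel on a point. Suppose that for every $\sigma$ the complex $\cT_\sigma(\cK)$ is a pure twistor structure placed in degree $0$. Then $\I_0(\cK)$ is a $\T$-equivariant vector bundle on $\M^s$ with a hyperholomorphic connection.
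\end{proposition}

\begin{proof}
By Lemma~\ref{flat} and its proof, $\I(\cK)$ and $\I(\mathbb D\cK)$ are vector bundles on $\cS$. Here $\mathbb D\cK$ is the dual kernel, whose Rees module is the first member of the pair attached to $\cK$.

We first build a bundle on the twistor space. Over $\lambda\neq0$ there is an antiholomorphic involution $\varsigma$ of $\cS$. It covers $\lambda\mapsto-1/\bar\lambda$, replaces the monodromy by its conjugate dual, and preserves the twistor sections. The twistor space of $\M^s$ is obtained by gluing $\cS$ to its complex conjugate by $\varsigma$ \cite{Si}. The local systems at $s$ and $\varsigma(s)$ have a tautological sesquilinear pairing. It is defined up to a scalar, and the scalar cancels in $\bU$. So we have a canonical pairing of $\bU_s$ with $\bU_{\varsigma(s)}$. It is holomorphic in $s$, and along a twistor section it is the one given by the harmonic metric.

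Multiply it by the pairing attached to $\cK$ and integrate over $C^\ell$. This pairs $\I(\mathbb D\cK)_s$ with $\I(\cK)_{\varsigma(s)}$. The result is holomorphic in $s$, because local sections of both bundles are represented by cocycles depending holomorphically on the parameter. Along $s_\sigma$ it is by definition the pairing of $\cT_\sigma(\cK)$, so it is perfect near $|\lambda|=1$. Gluing by it, we obtain a holomorphic bundle $\widetilde\cV$ on the twistor space which restricts to $\cT_\sigma(\cK)$ on the twistor line of $\sigma$.

The weight $w$ of $\cT_\sigma(\cK)$ is the slope of $\widetilde\cV$ on this line, so it does not depend on $\sigma$. Hence $\widetilde\cV(-w)$ is trivial on all twistor lines. By the Ward correspondence \cite{KV}, such bundles are equivalent to complex vector bundles on $\M^s$ with a connection whose curvature has type $(1,1)$ in all complex structures. It remains to show that our connection on $\I_0(\cK)$ is unitary.

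Represent $\cK$ by a bounded complex $\cK^\bullet$ of mixed Hodge modules with weight filtrations $\mathsf W$. Let $\cK_{\leq k}$ be the subcomplex with terms $\mathsf W_{k+i}\cK^i$. Then
\[
\cK_{\leq k}/\cK_{\leq k-1}=\bigoplus_i\gr^{\mathsf W}_{k+i}\cK^i[-i].
\]
Consider the transforms of the finitely many complexes $\cK_{\leq k}/\cK_{\leq k'}$ and $\gr^{\mathsf W}_k\cK^i$, without taking $S_\ell$-invariants. The dimensions of their fibre cohomology groups are constant on a dense Zariski open set $\M^\circ\subset\M^s$. By (T1) they are also constant along twistor sections. So the construction above makes all these groups into bundles on the twistor space of $\M^\circ$, and the maps in the long exact sequences relating them have constant rank.

The degree $0$ cohomology of the transform of $\cK_{\leq k}/\cK_{\leq k-1}$ is pure of weight $k$ on each line. Since $\widetilde\cV$ is pure of weight $w$, over $\M^\circ$ it is a subquotient of the single bundle with $k=w$. Choose polarisations of the $\gr^{\mathsf W}_{w+i}\cK^i$ and an ample class on $C^\ell$. They do not depend on $s$, so they give this bundle a Lefschetz decomposition and give each primitive part a real structure. By (T2) the real structure is positive on every twistor line. The corresponding connection is therefore unitary, and so is the connection on any parallel subquotient.

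Thus holonomy along loops in $\M^\circ$ preserves a Hermitian metric on the fibre of $\I_0(\cK)$ at a base point. Every smooth based loop in $\M^s$ is a $C^1$-limit of such loops, so the whole holonomy group preserves this metric.
\end{proof}

\section{The family of Hecke eigensheaves}\label{eigen}

\subsection{A kernel for the eigensheaves}

Let $\Bun^d$ be the stack of bundles of rank $n$ and degree $d$. Fix a large integer $e$. For $d$ large, let $Y$ be the variety of pairs consisting of a bundle $E\in\Bun^d$, all of whose quotient line bundles have degree greater than $e$, and a basis of $\Hom(K^{n-1},E)\cong\C^r$. It is a smooth irreducible open subset of a Quot scheme, and a $\GL_r$-torsor over an open substack of $\Bun^d$.

Let $Z\subset T^*Y$ be the pull-back of the stack of Higgs bundles, that is, the zero scheme of the moment map for $\PGL_r$. Write $Z_a$ for the fibres of $h:Z\to\cA$. The nilpotent cone $Z_0$ is Lagrangian \cite{La88} and is cut out by $\dim Y$ equations. It follows that $Z$ is a local complete intersection, flat over $\cA$.

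We take $d$ divisible by $n$, and use a fixed line bundle to identify $\M$ with the moduli space in degree $d$. For $d$ large the image of $Y$ contains all stable bundles and, after this twist, any prescribed finite set of bundles. Put $\ell=d-n(n-1)(g-1)$.

Let $\Bun'$ be the stack of pairs $(E,s:K^{n-1}\hookrightarrow E)$. The first basis vector gives a map $Y\to\Bun'$, invariant under the stabiliser $H\subset\GL_r$ of that vector. Let $\nu:Q\to\Bun'$ classify subsheaves $E^0\subset E$ of rank $n$ with a full flag and with isomorphisms of the successive quotients with $K^{n-1},\dots,K,\cO$, the first being given by $s$. The quotient $E/E^0$ defines a map $\alpha:Q\to\Coh_0^\ell$ to the stack of torsion sheaves of length $\ell$. The sum of the $n-1$ extension classes of the flag, each lying in $H^1(C;K)=\C$, is a function $\mathrm{ev}$ on $Q$.

\begin{theorem}[\cite{FGV,Ga,GR1,GR5}]\label{langlands}
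An irreducible flat connection $\nabla$ of rank $n$ determines simple holonomic $D$-modules $\Aut^d_\nabla$ on $\Bun^d$, $d\in\mathbb Z$, with the following properties. The isomorphisms hold up to shifts independent of $\nabla$.
\begin{enumerate}
\item Let $p$ and $q$ send a modification $E\subset E'$ of length one at $c'\in C$ to $E'$ and $(E,c')$. Then $q_*p^*\Aut^{d+1}_\nabla\cong\Aut^d_\nabla\boxtimes\nabla$.
\item Over the image of $Y$, the pull-back of $\Aut^d_\nabla$ to $\Bun'$ is $\nu_!(\alpha^*\mathcal L_\nabla\otimes\mathrm{ev}^*\exp)$. Here Laumon's sheaf $\mathcal L_\nabla$ is the $S_\ell$-invariant part of the direct image of $\nabla^{\boxtimes\ell}$ from the stack of full flags of torsion sheaves.
\item The characteristic cycle of $\Aut^d_\nabla|_Y$ is the cycle of the scheme $Z_0$.
\end{enumerate}
\end{theorem}

Parts 1 and 2 are the main theorem and the first construction of \cite{FGV}, completed by \cite{Ga}. Part 3 is proved in \cite{GR1}, given the geometric Langlands equivalence \cite{GR5}. That equivalence also shows that the eigensheaves of the two constructions agree.

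\begin{proposition}\label{kernel}
There is an $H$-equivariant kernel $\cK$ on $Y$ with $\cK*\nabla_\sigma\cong\Aut^d_{\nabla_\sigma}|_Y$ for all $\sigma\in\M^s$.
\end{proposition}

\begin{proof}
We use mixed Hodge modules on stacks \cite{Tu}. The stack of full flags of torsion sheaves is a small resolution of $\Coh_0^\ell\times_{C^{(\ell)}}C^\ell$. Let $\mathrm{IC}$ be the intersection complex of this fibre product, viewed as an $S_\ell$-equivariant Hodge module on $\Coh_0^\ell\times C^\ell$. By the projection formula $\mathcal L_\nabla=\mathrm{IC}*\nabla$.

Next we remove the exponential. Let $\Gm$ act on $Q$ by rescaling the isomorphism with the $i$th quotient with weight $\pm(i-1)$. The action is free along the fibres of $\nu$, and for the right sign $\mathrm{ev}$ has weight one. We obtain maps $\bar\nu$, $\bar\alpha$ and $\overline{\mathrm{ev}}$ from $Q/\Gm$ to $\Bun'$, $\Coh_0^\ell$ and $[\mathbb A^1/\Gm]$. The $!$-direct image of $\exp$ under $\mathbb A^1\to[\mathbb A^1/\Gm]$ is a shift of $Rj_*\C$, where $j$ is the inclusion of the open point \cite{La03}. Set
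\[
\cK'=(\bar\nu\times\mathrm{id}_{C^\ell})_!\big(\bar\alpha^*\mathrm{IC}\otimes\overline{\mathrm{ev}}^*Rj_*\mathbb Q\big).
\]
By base change and the projection formula, $\cK'*\nabla$ is a shift of the complex in Theorem~\ref{langlands}(2). We take for $\cK$ the appropriate shift of the pull-back of $\cK'$ to $Y\times C^\ell$.
\end{proof}

\subsection{The classical limit}

By Lemma~\ref{flat}, $\cG=\I_0(\cK)$ is a coherent sheaf on $T^*Y\times\M^s$, flat over $\M^s$. Its fibre $\cG_\sigma$ is the Higgs sheaf of the pure module $\cT_\sigma(\cK)$.

Let $\cA^\#\subset\cA^\el$ be the dense open set where the spectral curve $C_a$ is smooth and its Jacobian $J_a=h^{-1}(a)$ contains a point with stable underlying bundle. Such points form an open set $J_a^\circ$. For $a\in\cA^\#$ the variety $Z_a$ is a $\PGL_r$-torsor over an open subset of $J_a$, so it is smooth and irreducible. We keep the notation $\cP$ for pull-backs of the Poincar\'e sheaf.

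\begin{proposition}\label{limit}
The sheaf $\cG$ is scheme-theoretically supported on $Z\times_\cA\M^s$, and over $\cA^\#$ it is a line bundle on this scheme. For $a\in\cA^\#$ the restriction of $\cG\otimes\cP^{-1}$ to $Z_a\times J_a$ is an external tensor product.
\end{proposition}

\begin{proof}
For $i=0,1$ let $\cN^i$ be the moduli space of stable bundles of degree $d+i$. Fix $a\in\cA^\#$ and $\sigma\in J_a$, and let $U_\sigma$ be the corresponding line bundle on $C_a$. The eigensheaves of $\nabla_\sigma$ descend to simple $D$-modules on $\cN^0$ and $\cN^1$. The first is non-zero by Theorem~\ref{langlands}(3), and the second by the Hecke property used below. Let $\cT^i$ be their twistor modules from (T3), with Higgs sheaves $\cG^i_\sigma$. By uniqueness, $\cG_\sigma$ is the pull-back of $\cG^0_\sigma$ over the part of $Y$ where the bundle is stable.

Let $\cH$ be the variety of length one modifications $E\subset E'$ with $E\in\cN^0$. As $n$ divides $d$, a proper subbundle of $E'$ of rank $r'$ has degree at most $r'd/n$, so $E'$ is stable. Thus we have a smooth map $p:\cH\to\cN^1$ and a smooth projective map $q:\cH\to\cN^0\times C$. By Theorem~\ref{langlands}(1) and (T3), $q_*p^*\cT^1$ is, up to Tate twist, the external product of $\cT^0$ and the harmonic bundle of $\sigma$.

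We restrict this identity to $\lambda=0$. There $q_*p^*$ is, up to the twist by $\omega_q$, the transform along the derived intersection $\widetilde\cH$ of $p^*T^*\cN^1$ and $q^*T^*(\cN^0\times C)$ in $T^*\cH$. This intersection classifies inclusions of Higgs bundles $(E,\Phi)\subset(E',\Phi')$, and its map to $T^*C$ is the eigenvalue $\xi$ of $\Phi'$ on $E'/E$; see \cite{BB,DPS}. (We choose the sign in the identification of Higgs fields with covectors so that this holds.) In particular $\xi$ lies on the spectral curve of $\Phi$. The transform is $\cG^0_\sigma\boxtimes U_\sigma$, up to a fixed line bundle on $C$. So the spectral curve of any point in the support of $\cG^0_\sigma$ contains $C_a$, and hence equals it.

By (T4) it follows that $Z_a$ is a component of the support of $\cG_\sigma$. The cycles of $\cG_\sigma$ and of $Z_a$ both specialise to that of $Z_0$: the first by (T4) and Theorem~\ref{langlands}(3), the second by flatness of $h$. Their difference is effective and specialises to zero, so it vanishes. As $\cG_\sigma$ is Cohen--Macaulay and $Z_a$ is smooth, $\cG_\sigma$ is a line bundle on $Z_a$. By flatness, $\cG$ is a line bundle on $Z\times_\cA\M^s$ over $\cA^\#$. Again by flatness, the ideal of $Z\times_\cA\M^s$ annihilates $\cG$ everywhere.

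Over smooth spectral curves $\widetilde\cH$ has the expected dimension. It is the variety of pairs $(U,\xi)$, with $U$ a line bundle and $\xi$ a point on the spectral curve, and its map to $T^*\cN^1$ is the smooth map $\add(U,\xi)=U(\xi)$. Our identity becomes
\[
\add^*\cG^1_\sigma\otimes\kappa\cong\cG^0_\sigma\boxtimes U_\sigma\qquad\text{on }J_a^\circ\times C_a,
\]
where the line bundle $\kappa$ does not depend on $\sigma$. In particular $\cG^1_\sigma$ is a line bundle on the image of $\add$.

Let $o\in J_a$ be the origin. Let $\cP_\sigma$ denote the translation invariant line bundle on a component of $\Pic(C_a)$ which restricts to $U_\sigma$ on translates of $C_a$. Then $\cD^i=\cG^i_\sigma\otimes(\cG^i_o)^{-1}\otimes\cP_\sigma^{-1}$ satisfy $\add^*\cD^1\cong\cD^0\boxtimes\cO$. Extend $\cD^1$ to a line bundle on its component of $\Pic(C_a)$. It is trivial on the general translate of $C_a$. Restriction to $C_a$ is injective on $\Pic^0(J_a)$, so two general translates of $\cD^1$ are isomorphic. Hence $\cD^1$ is translation invariant, and by the same injectivity it is trivial. So $\cD^0$ is trivial too.

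We have shown that the class of $(\cG\otimes\cP^{-1})|_{Z_a\times\{\sigma\}}$ is independent of $\sigma$ on a fixed dense open subset of $Z_a$. Extend $\cG\otimes\cP^{-1}$ to $\overline Z_a\times J_a$, where $\overline Z_a$ is a smooth projective compactification. The classifying morphism $J_a\to\Pic(\overline Z_a)$ takes values in a coset of the countable group generated by the divisors outside that open subset. It is therefore constant, and the see-saw principle gives the last assertion.
\end{proof}

\section{Vanishing cycles at a very stable Higgs bundle}\label{vanishing}

\subsection{Generating functions}

Let $\cE=(E,\Phi)$ be a \emph{chain}: $E=E_0\oplus\dots\oplus E_k$ and $\Phi(E_i)\subset E_{i+1}K$. We do not assume that it is stable. Choose a basis of $\Hom(K^{n-1},E)$ compatible with the decomposition, with first vector in $E_0$. This gives points $y\in Y$ and $z=(y,\Phi)\in Z_0$.

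The grading of $E$ defines a cocharacter $\Gm\to H$ fixing $y$. Lift this action to $T^*Y$ and compose it with scalar multiplication in the fibres. With the right sign for the cocharacter, the resulting action fixes $z$. It preserves $Z$ and covers the scaling of Higgs fields. We say that a function $\varphi$ has degree $j$ if $\varphi(\zeta\cdot x')=\zeta^j\varphi(x')$ for $\zeta\in\Gm$.

\begin{definition}\label{gen}
Let $A$ be a representation of $\Gm$, and let $X$ be an invariant affine open neighbourhood of $x=(y,0)$ in $Y\times A$. Let $Z_X\subset T^*X$ be the pull-back of $Z$. Let $f$ be a function of degree one on $X$ with $df(x)=z$, and let
\[
W=(df)^{-1}(Z_X)\subset X.
\]
We call $f$ a \emph{generating function} at $\cE$ if $\C[W]$ is positively graded, with $\C$ in degree zero, and $h:W\to\cA$ is finite.
\end{definition}

The scheme $W$ is cut out by $\dim X-\dim\cA$ equations. For a generating function it is therefore a local complete intersection, finite and flat over $\cA$, and $x$ is its only point over $0$.

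\begin{lemma}\label{graph}
Let $\fl\subset T_zZ$ be a graded Lagrangian subspace of $T_z(T^*Y)$ such that all weights of $T_zZ/\fl$ are positive. Then there are $A$, $X$ and $f$ as above such that the graph of $df$ is transversal to $\fl\oplus A$ and $\C[W]$ is positively graded. Moreover $T_xW\cong T_zZ/\fl$.
\end{lemma}

\begin{proof}
Let $A_0$ be the image of $\fl$ in $T_yY$. Let $A$ be its dual, graded so that the evaluation pairing on $A_0\times A$ has degree one. Take an invariant affine neighbourhood $X$ of $x$, which exists by Sumihiro's theorem, and a function $f_0$ of degree one with $df_0(x)=z$. The tangent space to the graph of $df_0$ splits $T_z(T^*X)$ as $T_xX\oplus T_x^*X$. In this splitting the Lagrangian $\fl\oplus A$ is described by its image $A_0\oplus A\subset T_xX$ and a quadratic form $q_0$ of degree one on this image.

For $f_1\in\mathfrak m_x^2$, the graph of $d(f_0+f_1)$ is transversal to $\fl\oplus A$ exactly when $\mathrm{Hess}(f_1)-q_0$ is non-degenerate on $A_0\oplus A$. Choose $f_1$ of degree one so that this form is the evaluation pairing, and put $f=f_0+f_1$. Transversality gives $T_xW\cong T_zZ/\fl$.

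Let $W'\subset W$ be the closed subscheme defined by the homogeneous elements of $\mathfrak m_x$ of degree $\leq0$. Since the weights of $T_xW$ are positive, these elements vanish in the completed local ring of $W$ at $x$. So $W'$ contains a neighbourhood of $x$ in $W$. As the action contracts $W'$ to $x$, it is open in $W$. Finally, choose an invariant function on $X$ which is $1$ on $W'$ and $0$ on $W\setminus W'$, and remove its zeros from $X$.
\end{proof}

\begin{proposition}\label{vs}
A very stable Higgs bundle $\cE$ has a generating function for which $W$ maps isomorphically onto $W^+_\cE$.
\end{proposition}

\begin{proof}
Near $z$ the scheme $Z$ is smooth, and $Z\to\M^s$ is the symplectic reduction. The subspace $T_\cE^{\leq0}\M$ of non-positive weights is Lagrangian, since the symplectic form has weight one. Apply Lemma~\ref{graph} to its preimage $\fl$ in $T_zZ$. The graph of $df$ is then transversal to $Z_X$, so $W$ is smooth at $x$. Being positively graded, it is an affine space.

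All points of $W$ flow to $x$, so they are stable and map to $W^+_\cE$. The latter is a positively graded affine space with tangent space $T_\cE^{>0}\M$ \cite[Proposition 2.1]{HH}. The map $W\to W^+_\cE$ is equivariant and is an isomorphism on tangent spaces at the origin, so it is an isomorphism. By very stability $h^{-1}(0)\cap W=\{x\}$, and $h$ is finite by the graded Nakayama lemma.
\end{proof}

\subsection{Purity}

Fix a generating function $f$. Let $\cK_X$ and $\cG_X$ be the pull-backs of $\cK$ and $\cG$, the former shifted so that $\cK_X*\nabla_\sigma$ is a $D$-module. Let $i$ be the inclusion of $x$, and define a kernel on a point by
\[
\cK_f=i^*\phi_f\cK_X.
\]

We recall how $\phi_f$ is computed \cite{Sa88,Sa90}. Let $\cB=\cK_X[\partial_u]$ be the direct image under the graph embedding $u=f$, with its Hodge filtration $F$ and its increasing rational $V$-filtration. We index the latter so that $u\partial_u+\beta+1$ is nilpotent on $\gr_\beta=\gr^V_\beta\cB$. Then
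\[
\phi_f\cK_X=\bigoplus_{-1<\beta\leq0}\gr_\beta .
\]
For $\beta>-1$ the map $\partial_u:\gr_\beta\to\gr_{\beta+1}$ is a filtered isomorphism, up to a shift of $F$. The functor $R_FV_\beta$ is exact on mixed Hodge modules, and its values are coherent over $R_FV_0D$.

The formula for $\I$ makes sense for each of the filtered complexes $\cB'=\cB$, $V_\beta\cB$, $\cB/V_\beta\cB$, $\gr_\beta$. Put
\[
\Xi(\cB')=\Gamma\big(X;\DR_X\I(\cB')\big).
\]
This is a complex of quasi-coherent sheaves on $\cS$, with the de Rham complex placed in degrees $\leq0$. Let $\Xi_0(\cB')$ be its restriction to $\lambda=0$. The $\Gm$-equivariance of $\cK_X$ grades the cohomology sheaves of these complexes, compatibly with long exact sequences. In this grading $u$ has degree $1$, $\partial_u$ has degree $-1$ and functions on $\cS$ have degree $0$. We call it the \emph{internal} grading.

\begin{proposition}\label{pure}
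The sheaf $\cV_f=\I_0(\cK_f)$ is a $\T$-equivariant vector bundle on $\M^s$ with a hyperholomorphic connection. For $-1<\beta<0$ we have $\I_0(\gr_\beta)=0$. The complex $\I_0(\gr_0)$ is supported over $x$, and $\Xi_0(\gr_0)$ is $\cV_f$ placed in cohomological degree $0$ and internal degree $-1$.
\end{proposition}

\begin{proof}
Fix $\sigma$ and let $M=\cK_X*\nabla_\sigma$. This is a simple regular holonomic module with nilpotent characteristic variety. The vanishing cycles $\phi_fM$ are supported where $df$ lies in the characteristic variety \cite[\S8.6]{KS}, hence at $x$. Vanishing cycles and $i^*$ commute with $*\nabla_\sigma$. So $\cK_f*\nabla_\sigma$ is a vector space in degree $0$, equal to the de Rham cohomology of $\phi_fM$. Moreover the natural map
\begin{equation}\label{unit}
\phi_f\cK_X\longrightarrow i_*\cK_f
\end{equation}
becomes an isomorphism after applying $*\nabla_\sigma$.

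Let $\theta$ be the vector field generating the action on $X$. Since $f$ has degree one, $M[\partial_u]$ is an equivariant $D$-module on $X\times\mathbb A^1$, and its internal grading is given by the eigenvalues of $\theta+u\partial_u$. By Cartan's formula the Lie derivative along $\theta$ is null-homotopic on the de Rham complex of $X$. So on the de Rham cohomology of $\phi_fM$ the grading operator is $u\partial_u$. It follows that $u\partial_u$ is semisimple there, with integer eigenvalues. Therefore the summands with $-1<\beta<0$ vanish, the monodromy of $\phi_fM$ is trivial, and the internal degree is $-1$.

The twistor module $\cT_\sigma(\cK_X)$ is pure because $M$ is simple. Its vanishing cycles have trivial monodromy by (T1), so they are pure by (T2). By \eqref{unit} they are $i_*\cT_\sigma(\cK_f)$. Thus Proposition~\ref{hyper} applies to $\cK_f$.

Now apply Lemma~\ref{flat} to the non-unipotent part of $\phi_f\cK_X$ and to the cone of \eqref{unit}. This gives the remaining assertions, except for the internal degree at $\lambda=0$. As $\cV_f$ is a vector bundle and $\M^s$ is connected, it is enough to find this degree at $\cE_0$. The twistor section through $\cE_0$ is a $\T$-invariant affine line in $\cS$, on which $\bU$ is the Rees module of a Hodge filtration. Over this line $\Xi(\gr_0)\to\I(\cK_f)$ is a map of complexes of $\C[\lambda]$-modules whose Rees gradings are bounded below. It is a quasi-isomorphism modulo $\lambda$, hence a quasi-isomorphism. So $H^0\Xi(\gr_0)$ is a free $\C[\lambda]$-module of finite rank on this line. Its internal degree can therefore be read off at $\lambda=1$, where it is $-1$.
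\end{proof}

\subsection{Comparison with the upward flow}

\begin{proposition}\label{compare}
Over $\M^s\setminus h^{-1}(0)$ there is an isomorphism
\[
\cV_f\cong\pi_{2*}\big(\cG|_{W\times_\cA\M^s}\big).
\]
\end{proposition}

\begin{proof}
Let $\tau$ be the symbol of $\partial_u$. Then $\I_0(\cB)=\cG_X[\tau]$, where $u$ acts by $f$ and the symbol of a vector field $v$ on $X$ acts by $v-\tau\,v(f)$. At $\lambda=0$ the de Rham complex of $X$ is the Koszul complex of these operators. So $\Xi_0(\cB)$ is the direct image to $\M^s$ of
\[
\omega_X\otimes L\gamma^*\cG_X,\qquad \gamma:X\times\mathbb A^1\to T^*X,\quad\gamma(x',\tau)=\tau\,df(x').
\]
Let $B=\bigoplus_jB_j$ be $H^0\Xi_0(\cB)$ with its internal grading. The equivariant line bundle $\omega_X$ is trivial on the positively graded scheme $W$. By Proposition~\ref{limit}, setting $\tau=1$ gives
\begin{equation}\label{colim}
\pi_{2*}\big(\cG|_{W\times_\cA\M^s}\big)\cong B/(\tau-1)B\cong\varinjlim\big(B_{-1}\xrightarrow{\tau}B_{-2}\xrightarrow{\tau}\cdots\big).
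\end{equation}

We compute the limit from the triangle
\begin{equation}\label{triangle}
\Xi_0(V_{-1}\cB)\longrightarrow\Xi_0(\cB)\longrightarrow\Xi_0(\cB/V_{-1}\cB).
\end{equation}
The last term is filtered by the $\Xi_0(\gr_\beta)$ with $\beta>-1$. By Proposition~\ref{pure} and the isomorphisms $\partial_u$, it is $\bigoplus_{j\geq0}\cV_f\,\tau^j$ in cohomological degree $0$. Thus it has exactly one copy of $\cV_f$ in each negative internal degree, and $\tau$ identifies consecutive copies.

It remains to show that, away from $h^{-1}(0)$, the cohomology of the first term vanishes in sufficiently negative internal degrees. Before taking sections over $X$, this cohomology consists of graded sheaves on $X\times\M^s$ which are coherent over $\cO[u\tau]$. Note that $u\tau$ has degree $0$. Over $X\setminus\{x\}$ the complexes $\I_0(\gr_\beta)$ with $\beta>-1$ vanish, so there these sheaves agree with those of $\omega_X\otimes L\gamma^*\cG_X$. The latter are supported where $\tau\,df(x')$ is a point of $Z_X$ lying over $h(\sigma)$. If $h(\sigma)\neq0$ this forces $\tau\neq0$, and then $x'\in W$ because $Z_X$ is conic.

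So over $\M^s\setminus h^{-1}(0)$ these sheaves are annihilated by a power of the ideal of $W$. They are finite extensions of finitely generated graded modules over $\C[W][u\tau]\otimes\cO_{\M^s}$. This ring has no elements of negative degree, so their degrees are bounded below. By \eqref{triangle}, $B_{-j}\to\cV_f\,\tau^{j-1}$ is an isomorphism for $j\gg0$, and \eqref{colim} gives the result.
\end{proof}

\section{Mirrors of upward flows}\label{mirror}

Choose $d$ so large that $Y$ contains points for both $\cE$ and $\cE_0$. Let $\cV_0$ be the bundle attached to a generating function of $W_0^+$ from Proposition~\ref{vs}. By Propositions~\ref{limit} and~\ref{compare} it is a line bundle. For a generating function $f$ at $\cE$ put
\[
\Lambda_f=\cV_f\otimes\cV_0^{-1}.
\]
By Proposition~\ref{pure} this is a $\T$-equivariant hyperholomorphic bundle on $\M^s$.

\begin{proposition}\label{generic}
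We have $\Lambda_f=\pi_{2*}\cQ$ for a maximal Cohen--Macaulay sheaf $\cQ$ on $W\times_\cA\M^s$. Over a dense open subset of $\cA$, the sheaf $\cQ$ is isomorphic to the pull-back of $\cP$.
\end{proposition}

\begin{proof}
Proposition~\ref{compare} gives an action of $\C[W]$ on $\Lambda_f$ away from $h^{-1}(0)$. This locus has codimension at least two, so the action extends to $\M^s$ and defines $\cQ$. Since $\pi_2$ is finite and $\Lambda_f$ is locally free, $\cQ$ is maximal Cohen--Macaulay.

Now work over $\cA^\#$. The bundle $\cP$ is trivial along $W_0^+\times_\cA\M^s$, so $\cV_0$ is the restriction of $\cG\otimes\cP^{-1}$ along a lift of $W_0^+$ to $Z$. By the last part of Proposition~\ref{limit}, the line bundle $\cG\otimes\cP^{-1}\otimes\pi_2^*\cV_0^{-1}$ is trivial on every fibre of the projection to $Z$. As $Z$ is smooth over $\cA^\#$, it is the pull-back of a line bundle on $Z$. Since $W$ is finite over $\cA$, that line bundle becomes trivial on $W$ after shrinking $\cA^\#$.
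\end{proof}

We recall from \cite{Ar} that $\cP$ has rank one and is flat over each factor with maximal Cohen--Macaulay fibres. It is the canonical extension of the Poincar\'e line bundle. In particular it is symmetric, $\T$-equivariant, and trivialised when one argument lies on $W_0^+$.

\begin{proof}[Proof of Theorem~\ref{main}]
Take $f$ from Proposition~\ref{vs}, so that $W=W^+_\cE$, and put $\Lambda_\cE=\Lambda_f$. Let $W^\el=W\cap\M^\el$ and $R=W\times_\cA\M^\el$. The projection $R\to W^\el$ is flat and projective. Its fibres are compactified Jacobians of integral planar curves, so they are integral and Cohen--Macaulay, and the general one is smooth. Hence $R$ is normal, and every prime divisor of $R$ which does not dominate $W$ is the preimage of a divisor in $W$. Such a divisor is principal, because $W$ is an affine space. The sheaves $\cQ|_R$ and $\cP|_R$ are reflexive of rank one and agree outside finitely many such divisors. They are therefore isomorphic, and $\Lambda_\cE$ extends $S(\cO_W)$.

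For general $a$ we have
\begin{equation}\label{split}
\Lambda_\cE|_{J_a}=\bigoplus_{w\in W\cap J_a}\cP_w.
\end{equation}
The summands are distinct elements of $\Pic^0(J_a)$, so there are no non-zero maps between them. Hence $\zeta\in\T$ must carry $\cP_w$ to $\cP_{\zeta\cdot w}$. This shows that the equivariant structure is compatible with the action of $\C[W]$, so $\cQ$ is equivariant.

The restriction of $\cQ$ to $W\times_\cA W_0^+=W$ has rank one, and its direct image $\Lambda_\cE|_{W_0^+}$ is locally free. So it is an equivariant line bundle on the affine space $W$. After twisting $\Lambda_\cE$ by a character of $\T$, it is equivariantly trivial. This proves part 3. The isomorphism $\cQ|_R\cong\cP|_R$ is unique up to a unit on $W^\el$, so exactly one choice respects the trivialisations along $W_0^+$. That choice is equivariant, which completes part 1.

For part 2 only irreducibility remains. A parallel idempotent of $\Lambda_\cE$ is holomorphic, so by \eqref{split} it selects a subset of $W\cap J_a$ which varies continuously with $a$. Every dense Zariski open subset of $W$ is connected, so this subset is empty or everything.

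For the converse, note that the polynomials which factor in degrees $n'$ and $n-n'$ have codimension $2n'(n-n')(g-1)-1$ in $\cA$. So $\cA\setminus\cA^\el$ has codimension at least two unless $(g,n)=(2,2)$. For any stable fixed point $\cE$, the restriction of $S(\cO_{W^+_\cE})$ to the Hitchin section is $h_*\cO_{W^+_\cE}|_{\cA^\el}$. If this is a non-zero vector bundle of finite rank, its sections form a finite $\C[\cA]$-module which contains $\C[W^+_\cE]$. Then $W^+_\cE\cap h^{-1}(0)$ is a finite cone, and so equals $\{\cE\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{recip}]
The sheaves $h_*(\Lambda_\cE|_{W^+_\cF})$ and $h_*(\Lambda_\cF|_{W^+_\cE})$ are equivariant vector bundles on $\cA$. By the symmetry of $\cP$, over $\cA^\el$ both are the direct image of $\cP|_{W^+_\cE\times_\cA W^+_\cF}$. The complement of $\cA^\el$ has codimension at least two, so they are isomorphic. An equivariant vector bundle on a positively graded affine space is trivial. Hence the two sides have characters $m_{\cE,\cF}(t)\,m_\cF(t)$ and $m_{\cF,\cE}(t)\,m_\cE(t)$, each multiplied by $\chi_\T(\C[\cA])$.
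\end{proof}

\section{Unstable chains}\label{chains}

We now prove Theorem~\ref{unstable}. After tensoring with a line bundle we may assume that $d=\sum d_i$ is large. The definitions of $Y$ and $Z$, and Lemma~\ref{graph}, do not require $n$ to divide $d$.

By \eqref{gaps} consecutive slopes differ by more than $2g-2$. So every bundle in the stratum is a direct sum $E=\bigoplus E_i$ of semistable bundles of ranks $n_i$ and slopes $\mu_i$. Put $\fg_j=\bigoplus_i\sHom(E_i,E_{i+j})$. The conormal space to the stratum at $E$ is $\bigoplus_{j\geq1}H^0(C;\fg_jK)$, which consists of nilpotent Higgs fields. The closure of the conormal bundle is thus a component $N$ of $Z_0$.

The bundle $\sHom(E_{i-1},E_i)K$ is semistable of slope greater than $2g-1$, so it is globally generated. Since $n_{i-1}<n_i$, non-injective matrices have codimension at least two. Hence for general $\Phi\in H^0(C;\fg_1K)$ each map $E_{i-1}K^{-1}\to E_i$ is the inclusion of a subbundle. Let $Q_i$ be the quotient, with $Q_0=E_0$.

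\begin{lemma}\label{rigid}
For $j\geq0$ the map $\ad\Phi:\fg_j\to\fg_{j+1}K$ is surjective. For $j\geq1$ its kernel $\fz_j$ has $H^1(C;\fz_j)=0$ and $\dim H^0(C;\fz_j)=e_j$. The general point of $N$ is a chain.
\end{lemma}

\begin{proof}
The map $\ad\Phi$ is triangular with respect to the index $i$. Its diagonal entries are, up to sign, the restriction maps $\sHom(E_i,E_{i+j})\to\sHom(E_{i-1}K^{-1},E_{i+j})$. These are surjective. So $\ad\Phi$ is surjective, and $\fz_j$ has a filtration with quotients $\sHom(Q_i,E_{i+j})$.

Apply the semistability of $E_i$ to the preimage of a subsheaf of $Q_i$. This bounds the slope of the subsheaf by $\mu_i+n_{i-1}(\mu_i-\mu_{i-1}+2g-2)$. By \eqref{gaps} we get $\Hom(E_{i+j},Q_iK)=0$ for $j\geq1$, and Serre duality gives $H^1(C;\fz_j)=0$. Then $\dim H^0(C;\fz_j)=\chi(\fg_j)-\chi(\fg_{j+1}K)=e_j$.

It follows that $H^0(C;\fg_j)\to H^0(C;\fg_{j+1}K)$ is onto for $j\geq1$. Take a conormal vector with component $\Phi$ in $\fg_1K$. Its higher components can be removed one at a time, by conjugating with automorphisms $1+v$ where $v\in H^0(C;\fg_j)$.
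\end{proof}

\begin{proof}[Proof of Theorem~\ref{unstable}]
Let $\cE$ be a general chain in $N$. The corresponding point $z$ is a smooth point of $(Z_0)_{\mathrm{red}}$. Let $\fl=T_zN$, a graded Lagrangian subspace. Let $\bH^*$ be the hypercohomology of the deformation complex of $\cE$. Its part of weight $-j$ is $\bH^*(\fg_j\to\fg_{j+1}K)$, and Serre duality pairs weight $-j$ in $\bH^i$ with weight $j+1$ in $\bH^{2-i}$. By Lemma~\ref{rigid}:
\begin{itemize}
\item $\bH^1=\bH^1_0\oplus\bH^1_1$ has only the weights $0$ and $1$;
\item $\bH^2$ has only positive weights, and for $j\geq1$ the weight $j+1$ has multiplicity $e_j$.
\end{itemize}

The quotient of $T_zZ$ by the tangent space to the $\GL_r$-orbit is $\bH^1$. As chains are dense in $N$ and $\cE$ is general, the image of $\fl$ in $\bH^1$ is the space $\bH^1_0$ of deformations of $\cE$ as a chain. Hence $T_zZ/\fl=\bH^1_1$, and Lemma~\ref{graph} applies. The graph of $df$ is transversal to $N$, so $x$ is isolated in the cone $W\cap h^{-1}(0)$. Thus $h:W\to\cA$ is finite and $f$ is a generating function.

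The degree of $W\to\cA$ is the length of the intersection of the graph of $df$ with the pull-back of $Z_0$. The scheme $Z_0$ is Cohen--Macaulay, and the graph is transversal to its smooth reduction. So this length is the multiplicity of $N$.

Since $W$ is a positively graded local complete intersection, its degree over $\cA$ is given by the weighted B\'ezout theorem. It is the product of the weights of $\cA$ divided by the product of the weights of the virtual tangent space of $W$ at $x$. In the representation ring of $\Gm$ we have
\[
T_z^{\mathrm{vir}}Z=\mathfrak{gl}_r-\bH^0+\bH^1-\bH^2+\C_1,\qquad \fl=\mathfrak{gl}_r-\bH^0+\bH^1_0.
\]
Here the line $\C_1$ of weight one removes the trace from the obstruction space. By transversality
\[
T_x^{\mathrm{vir}}W=T_z^{\mathrm{vir}}Z-\fl=\bH^1_1+\C_1-\bH^2.
\]
Weights equal to one do not affect the product, and for $i\geq2$ the weight $i$ occurs $(2i-1)(g-1)$ times in $\cA$. This gives the formula for $m$. When $n$ divides $d$, Proposition~\ref{generic} shows that $\Lambda_f$ is the required bundle.
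\end{proof}

\begin{remark}
For type $(1,2)$ the formula reads $m=2^{\,g-1-2d_0+d_1}\,3^{\,5g-5}$. This is the value at $t=1$ of the virtual multiplicity which Hausel and Hitchin compute for stable chains of this type \cite[\S5.1]{HH}. They also find that all stable chains of type $(1,3)$ are wobbly. Theorem~\ref{unstable} shows that their formula nevertheless holds for this type once the chain is sufficiently unstable.
\end{remark}

\section{Further issues}\label{further}

We have not decided which components of the fixed point set of $\M^s$ contain a very stable Higgs bundle. Nor have we described the mirror of a wobbly upward flow. Lemma~\ref{graph} still provides a function $f$ in that case, but the vanishing cycles need no longer be supported at one point, and the argument of Proposition~\ref{pure} does not apply.

The bundle $\Lambda_\cE$ is constructed on the stable locus, where the hyperk\"ahler metric is defined. We prove nothing about its behaviour near strictly semistable Higgs bundles, or about the asymptotics of its connection.

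Finally, the arguments of Section~\ref{vanishing} make little use of the group $\GL_n$. An extension of Theorem~\ref{main} to Langlands dual groups would chiefly require substitutes for Propositions~\ref{kernel} and~\ref{limit}.

\begin{thebibliography}{FGV}

\bibitem[Ar]{Ar} D.~Arinkin, Autoduality of compactified Jacobians for curves with plane singularities, \emph{J. Algebraic Geom.} \textbf{22} (2013).

\bibitem[BB]{BB} R.~Bezrukavnikov and A.~Braverman, Geometric Langlands correspondence for $D$-modules in prime characteristic: the $\GL(n)$ case, \emph{Pure Appl. Math. Q.} \textbf{3} (2007).

\bibitem[CC]{CC} \emph{A proof of the Gaitsgory--Raskin characteristic cycle identity in geometric Langlands for central quotients of $\mathrm{SL}_n$}, arXiv:2612.51055.

\bibitem[DP]{DP} R.~Donagi and T.~Pantev, Geometric Langlands and non-abelian Hodge theory, \emph{Surveys in Differential Geometry} \textbf{13} (2009).

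\bibitem[DPS]{DPS} R.~Donagi, T.~Pantev and C.~Simpson, Twistor Hecke eigensheaves in genus 2, arXiv:2403.17045.

\bibitem[Fa]{Fa} D.~Fang, On Fourier--Mukai transforms of upward flows for Hitchin systems, arXiv:2504.04309.

\bibitem[FR]{FR} J.~F\ae rgeman and S.~Raskin, Non-vanishing of geometric Whittaker coefficients for reductive groups, arXiv:2207.02955.

\bibitem[FGV]{FGV} E.~Frenkel, D.~Gaitsgory and K.~Vilonen, On the geometric Langlands conjecture, \emph{J. Amer. Math. Soc.} \textbf{15} (2002).

\bibitem[Ga]{Ga} D.~Gaitsgory, On a vanishing conjecture appearing in the geometric Langlands correspondence, \emph{Ann. of Math.} \textbf{160} (2004).

\bibitem[GR1]{GR1} D.~Gaitsgory and S.~Raskin, Proof of the geometric Langlands conjecture I: construction of the functor, arXiv:2405.03599.

\bibitem[GR5]{GR5} D.~Gaitsgory and S.~Raskin, Proof of the geometric Langlands conjecture V: the multiplicity one theorem, arXiv:2409.09856.

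\bibitem[Go]{Go} M.~Gonz\'alez, Very stable regular $G$-Higgs bundles, arXiv:2503.01289.

\bibitem[HH]{HH} T.~Hausel and N.~Hitchin, Very stable Higgs bundles, equivariant multiplicity and mirror symmetry, \emph{Invent. Math.} \textbf{228} (2022).

\bibitem[Hi]{Hi} N.~Hitchin, The Dirac operator, in \emph{Invitations to Geometry and Topology}, Oxford University Press, 2002.

\bibitem[KV]{KV} D.~Kaledin and M.~Verbitsky, Non-Hermitian Yang--Mills connections, \emph{Selecta Math.} \textbf{4} (1998).

\bibitem[KW]{KW} A.~Kapustin and E.~Witten, Electric-magnetic duality and the geometric Langlands program, \emph{Commun. Number Theory Phys.} \textbf{1} (2007).

\bibitem[KS]{KS} M.~Kashiwara and P.~Schapira, \emph{Sheaves on Manifolds}, Springer, 1990.

\bibitem[La88]{La88} G.~Laumon, Un analogue global du c\^one nilpotent, \emph{Duke Math. J.} \textbf{57} (1988).

\bibitem[La03]{La03} G.~Laumon, Transformation de Fourier homog\`ene, \emph{Bull. Soc. Math. France} \textbf{131} (2003).

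\bibitem[MZ]{MZ} A.~Minets and F.~\v Zivanovi\'c, Equivariant multiplicities and mirror symmetry for Hilbert schemes, arXiv:2602.14897.

\bibitem[Mo11]{Mo11} T.~Mochizuki, \emph{Wild harmonic bundles and wild pure twistor $D$-modules}, Ast\'erisque \textbf{340} (2011).

\bibitem[Mo15]{Mo15} T.~Mochizuki, \emph{Mixed Twistor $D$-modules}, Lecture Notes in Math. \textbf{2125}, Springer, 2015.

\bibitem[NT]{NT} D.~Nadler and J.~Taylor, The Whittaker functional is a shifted microstalk, arXiv:2206.09216.

\bibitem[PN]{PN} A.~Pe\'on-Nieto, Wobbly moduli of chains, equivariant multiplicities and $\mathrm U(n_0,n_1)$-Higgs bundles, arXiv:2303.08563.

\bibitem[Sab]{Sab} C.~Sabbah, \emph{Polarizable twistor $D$-modules}, Ast\'erisque \textbf{300} (2005).

\bibitem[SS]{SS} C.~Sabbah and M.~Saito, Kontsevich's conjecture on an algebraic formula for vanishing cycles of local systems, \emph{Algebr. Geom.} \textbf{1} (2014).

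\bibitem[Sa88]{Sa88} M.~Saito, Modules de Hodge polarisables, \emph{Publ. Res. Inst. Math. Sci.} \textbf{24} (1988).

\bibitem[Sa90]{Sa90} M.~Saito, Mixed Hodge modules, \emph{Publ. Res. Inst. Math. Sci.} \textbf{26} (1990).

\bibitem[Si]{Si} C.~Simpson, The Hodge filtration on nonabelian cohomology, \emph{Proc. Sympos. Pure Math.} \textbf{62}, Part 2 (1997).

\bibitem[Tu]{Tu} S.~Tubach, Mixed Hodge modules on stacks, arXiv:2407.02256.

\end{thebibliography}

\end{document}
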